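\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{lemalpha}[thmalpha]{Lemma}
\newtheorem{coralpha}[thmalpha]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{facts}[thm]{Facts}
\newtheorem{construction}[thm]{Construction}
\newtheorem{nota}[thm]{Notation}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}
\newcommand{\cB}{\mathcal B}\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}\newcommand{\cI}{\mathcal I}
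\newcommand{\bbA}{\mathbb A}\newcommand{\bbC}{\mathbb C}
\newcommand{\bbE}{\mathbb E}\newcommand{\bbJ}{\mathbb J}
\newcommand{\bbN}{\mathbb N}\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\LF}{L(\mathbb F_\infty)}

\begin{document}
\title{Graph norms and the Jones indices of a separable $\rm II_1$ factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The index set of a $\rm II_1$ factor consists of the Jones indices of its irreducible subfactors.
Popa has proposed that the index set of the hyperfinite factor contains only squared norms of graphs. This would give it a gap above $4$, although it contains a half-line.
We construct a $\rm II_1$ factor with separable predual that behaves in this way.
Its index set contains $[12,\infty)$, and the closure of its index set is exactly the set of squared graph norms.
The restriction comes from a graph with a bounded positive eigenvector, which we attach to every finite index subfactor.
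\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{Jones index} of an inclusion of $\rm II_1$ factors, when finite, lies in the set
$\bbJ=\{4\cos^2(\pi/n): n\ge3\}\cup[4,\infty)$ \cite{Jon83}.
For a fixed $\rm II_1$ factor $M$, write $\cI(M)$ for the set of indices of its finite index subfactors, and $\cC(M)$ for the set of indices of the irreducible ones.
We call $\cC(M)$ the \emph{index set} of $M$.

Index sets have been computed at two extremes.
At one, $\cC(\LF)=\bbJ$ \cite{Rad94,SU02,PS03}.
At the other, $\cC(M)$ is countable when $M$ has property (T) \cite{PP86}, it consists of integers for crossed products by free ergodic probability measure preserving actions of non-elementary hyperbolic groups \cite{PV14}, and many countable sets can be prescribed \cite{Vae08,DV11,FR13}.

The hyperfinite factor $R$ is expected to lie in between.
Let $\bbE^2$ be the set of squared norms of finite or infinite bipartite graphs.
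It contains $[2+\sqrt5,\infty)$, is countable below $2+\sqrt5$, and misses the interval $(4,4.026)$.
Popa has proposed that $\cC(R)\subset\bbE^2$, and he proved this restriction for weakly amenable subfactors \cite{Pop23}.
On the existence side, it was recently shown that $[16,\infty)\subset\cC(R)$ \cite{HL26}; see also \cite{Kit26,BN26}.
This raises a basic question. Does any separable $\rm II_1$ factor show the predicted pattern, a half-line of indices together with gaps above $4$?
As far as we know, no separable $\rm II_1$ factor has been shown to have an uncountable index set different from $\bbJ$.

An example has to solve two problems at once:
\begin{enumerate}[label=(P\arabic*)]
\item\label{P:exist} the \emph{existence} problem of building a continuum of subfactors inside one separable factor, and
\item\label{P:restrict} the \emph{restriction} problem of controlling all subfactors of that factor.
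\end{enumerate}
The usual tools for these problems conflict.
Rigidity arguments for \ref{P:restrict} leave countably many possibilities.
A trace scaling flow solves \ref{P:exist}, but after a free product it produces every index above $4$.
Our main result solves both problems.

\begin{thmalpha}\label{thm:Main}
There is a $\rm II_1$ factor $M$ with separable predual such that
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\cC(M)$ contains $[12,\infty)$, the numbers $4\cos^2(\pi/n)$, and $\|\Gamma\|^2$ for every finite bipartite graph $\Gamma$ with $\|\Gamma\|>2$, and
\item $\cI(M)\subset\bbE^2$.
\end{enumerate}
In particular, the closure of $\cC(M)$ is $\bbE^2$, and $M$ has no subfactor with index in $(4,4.026)$.
\end{thmalpha}

The factor $M$ is not hyperfinite, and Theorem \ref{thm:Main} does not decide whether $\cC(R)\subset\bbE^2$.
Below $12$, we determine $\cC(M)$ only up to closure.

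For \ref{P:exist}, we first reduce to building subfactors that need not be irreducible.

\begin{lemalpha}\label{lem:Irreducible}
If $P$ is a $\rm II_1$ factor, $\lambda\in\cI(P)$, and $\lambda>4$, then $\lambda\in\cC(P*\LF)$.
\end{lemalpha}

We build $M$ from copies of a factor $Q$ that has only trivial finite index bimodules.
The copies are placed over a measure space, and each has a \emph{weight} $w\in(0,1]$.
A finite index subfactor of $M$ then determines a graph on these copies.
We link copies whose weights have algebraic ratio, and this forces $w$ to be an eigenvector of the graph.
Since $w$ is bounded, a small eigenvalue must be the norm of the graph, which solves \ref{P:restrict}.
The upper bound on the weights rules out trace scaling automorphisms.
However, a crossed product by $\bbZ/2$ can move that bound by any factor in $[1/2,1]$.
This is the source of the half-line, and it also gives the following.

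\begin{coralpha}\label{cor:Virtual}
The factor $M$ has trivial fundamental group, but for every $t\in[1/2,1]$ it has an index two subfactor isomorphic to the amplification $M^t$.
\end{coralpha}

Several ingredients come from earlier work.
Building subfactors from operator valued free systems goes back to \cite{Pop93,PS03}, and the use of $SU_q(2)$ to obtain irreducibility to \cite{SU02}.
The factor $Q$ is due to Vaes \cite{Vae08}, and we locate it inside $M$ by the methods of \cite{IPP08,Vae08}.
Popa and Vaes used commutation with a countable group of translations to control scaling constants in \cite{PV10a}.

\section{Background}

In this section, we fix notation and state the results that we quote.

\subsection{Bimodules and graphs}

\begin{nota}
Von Neumann algebras have separable predual and a fixed normal semifinite faithful trace. Inclusions preserve the trace.
The \emph{coarse} $B$-bimodule is $L^2(B)\otimes L^2(B)\otimes\ell^2$, with infinite multiplicity.
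A bimodule is \emph{weakly coarse} if it is weakly contained in a coarse one.
We write $\prec$ for Popa's intertwining relation.

A finite index bimodule $X$ over a $\rm II_1$ factor $M$ has left and right dimensions $l(X)$ and $r(X)$.
They add under direct sums and multiply under fusion, and $l(X)r(X)\in\cI(M)$.
We use the same notation for the corresponding bimodule over $M\otimes B(\ell^2)$.

A bimodule over $L^\infty(Y)$ is determined by a measure class on $Y\times Y$ and a multiplicity function $n(y,y')$.
We call it \emph{discrete} if it is carried by the graphs of countably many nonsingular partial bijections.
Fusion of discrete bimodules multiplies the matrices $n$.
\end{nota}

\begin{facts}\label{facts:Graphs}
The following can be found in \cite{CDG82,She89,GHJ89}; see also \cite[\S1]{Pop23}.
\begin{enumerate}[label=(G\arabic*)]
\item\label{G:set}
The set $\bbE^2$ is the closure of the set of squared norms of finite bipartite graphs.
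It contains $[2+\sqrt5,\infty)$, misses $(4,4.026)$, and agrees with $\bbJ$ below $4$.
\item\label{G:tree}
Let $\Gamma_L$ be a path of length $2L$ with one pendant edge at its midpoint.
Then $\|\Gamma_L\|^2\to2+\sqrt5$ as $L\to\infty$.
\end{enumerate}
\end{facts}

\begin{facts}\label{facts:Tunnel}
Let $B_0\subset B_1$ be a connected inclusion of finite direct sums of $\rm II_1$ factors, equipped with its Markov trace.
We call it \emph{homogeneous of index $\lambda$} if the center valued dimension of $L^2(B_1)$ over $B_0$ is the constant $\lambda$.
Every finite index subfactor is homogeneous.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T:tunnel}
A homogeneous inclusion has an infinite Jones tunnel \cite[\S1]{Pop95}, \cite{BCEGP}.
The Jones projections of the tunnel generate a copy of Jones' hyperfinite subfactor $T_0\subset T_1$ of index $\lambda$. This copy forms a nondegenerate commuting square with $B_0\subset B_1$.
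\item\label{T:small}
If $\lambda<4$, then $T_0\subset T_1$ contains a nondegenerate commuting square copy of an inclusion $D_0\subset D_1$ of finite dimensional algebras \cite{Jon83,GHJ89}.
\item\label{T:large}
If $\lambda>4$, then $T_0\subset T_1$ is locally trivial \cite[\S5]{PP86}.
After tensoring with $B(\ell^2)$, it becomes $\{\diag(x,\theta(x)):x\in\cT\}\subset M_2(\cT)$.
Here $\cT$ is a $\rm II_\infty$ factor, and $\theta$ is an automorphism with $\Tr\circ\,\theta=\kappa\Tr$ for some $\kappa>1$.
\end{enumerate}
\end{facts}

\subsection{Circular algebras}

Given a $B$-bimodule $H$, form the Fock bimodule
$$
\mathcal F(H)=L^2(B)\oplus\bigoplus_{n\ge1}(H\oplus\overline H)^{\otimes_Bn}.
$$
Let $\Phi(B,H)$ be the von Neumann algebra generated by $B$ and the operators $c(\xi)=\ell(\xi)+\ell(\overline\xi)^*$. Here $\xi\in H$ is left and right bounded, and $\ell$ denotes left creation.

\begin{facts}[{\cite{Shl99}, \cite[\S3]{KV19}}]\label{facts:Phi}
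The algebra $\Phi(B,H)$ has the following properties.
\begin{enumerate}[label=($\Phi$\arabic*)]
\item\label{Phi:trace}
The trace of $B$ extends to $\Phi(B,H)$, and $L^2(\Phi(B,H))=\mathcal F(H)$.
\item\label{Phi:amalgam}
We have $\Phi(B,H\oplus H')=\Phi(B,H)*_B\Phi(B,H')$.
For $A\subset B$ and an $A$-bimodule $H$, we have $\Phi(B,L^2(B)\otimes_AH\otimes_AL^2(B))=B*_A\Phi(A,H)$.
In particular, if the trace is a state and $H$ is coarse, then $\Phi(B,H)=B*\LF$.
\item\label{Phi:corner}
If $f\in B$ is a projection of central support $1$, then $f\Phi(B,H)f=\Phi(fBf,fHf)$.
\end{enumerate}
The references treat finite traces. The semifinite case is obtained by amplification, as in \ref{Phi:corner}.
\end{facts}

\subsection{Rigidity}

Let $G=\bbQ^2\rtimes SL_2(\bbQ)$ act affinely on $\bbQ^2$, and set $G_1=\bbZ^2\rtimes SL_2(\bbZ)$.

\begin{thm}[{\cite[\S2]{Vae08}}]\label{thm:Vaes}
There are an atomic probability space $X_0$ and a scalar $2$-cocycle $\Omega$ on $G$ such that $Q=L^\infty(X_0^{\bbQ^2})\rtimes_\Omega G$ is a $\rm II_1$ factor, and every finite index $Q$-bimodule is a multiple of $L^2(Q)$.
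\end{thm}

We fix this factor $Q$ and put $Q_0=L_\Omega(\bbZ^2)$ and $Q_1=L_\Omega(G_1)$.
The pair $(G_1,\bbZ^2)$ has relative property (T), so $Q_0\subset Q_1$ is a rigid inclusion with $Q_0$ diffuse.
Hence the factor $Q_1$ does not have the Haagerup property \cite{Pop06}.
Only translations have a finite orbit under conjugation by $\bbZ^2$, and $\bbZ^2$ acts on $X_0^{\bbQ^2}$ in a mixing way.
Therefore $Q_0'\cap Q\subset L_\Omega(\bbQ^2)$, and $Q_0'\cap Q$ is amenable.

\begin{thm}[{\cite[Thm.~4.3]{IPP08}, \cite[Thm.~5.4]{PV10b}}]\label{thm:IPP}
Let $N=N_1*_AN_2$ be a tracial amalgamated free product, and let $D\subset pM_n(N)p$ be a rigid inclusion.
Then either $D\prec A$, or the algebra generated by the normalizer of $D$ intertwines into $N_1$ or $N_2$.
\end{thm}

We also use that intertwining reverses under relative commutants \cite[Lem.~3.5]{Vae08}: if $D\subset pM_n(N)p$ and $D\prec A$, then $A'\cap N\prec D'\cap pM_n(N)p$.

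\section{Forms of bimodules}

In this section, we prove Lemma \ref{lem:Irreducible} and set up our method for building subfactors.

\subsection{Forms give subfactors}

\begin{defn}
Let $B_0\subset B_1$ have conditional expectation $E$, and let $K_1$ be a $B_1$-bimodule.
A closed $B_0$-subbimodule $K_0\subset K_1$ is a \emph{form} of $K_1$ if both multiplication maps
$$
L^2(B_1)\otimes_{B_0}K_0\to K_1
\qquad\text{and}\qquad
K_0\otimes_{B_0}L^2(B_1)\to K_1
$$
are unitary.
For the first map, this means that $B_1K_0$ is total in $K_1$ and that $\langle\xi,b\eta\rangle=\langle\xi,E(b)\eta\rangle$ for all $\xi,\eta\in K_0$ and $b\in B_1$.
\end{defn}

\begin{lem}\label{lem:FormInclusion}
If $K_0$ is a form of $K_1$, then $N_0=\Phi(B_0,K_0)$ embeds in $N_1=\Phi(B_1,K_1)$, and
$L^2(N_1)\cong L^2(N_0)\otimes_{B_0}L^2(B_1)$ as left $N_0$-modules.
In particular, if $N_0,N_1$ are factors and $L^2(B_1)$ has constant dimension $\lambda$ over $B_0$, then $[N_1:N_0]=\lambda$.
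\end{lem}
\begin{proof}
The definition is symmetric in left and right, so $K_0\oplus\overline{K_0}$ is a form of $K_1\oplus\overline{K_1}$.
Applying the second unitary repeatedly gives $\mathcal F(K_1)=\mathcal F(K_0)\otimes_{B_0}L^2(B_1)$.
Under this identification, the left action of $B_0$ and the creation operators of vectors in $K_0\oplus\overline{K_0}$ act on the first tensor factor only.
\end{proof}

\begin{lem}\label{lem:InduceForm}
Let $(T_0\subset T_1)\subset(B_0\subset B_1)$ be any nondegenerate commuting square, and let $K_0\subset K_1$ be a form for $T_0\subset T_1$.
Put $\widetilde K_i=L^2(B_i)\otimes_{T_i}K_i\otimes_{T_i}L^2(B_i)$.
Then $\widetilde K_0$ is a form of $\widetilde K_1$.
\end{lem}
\begin{proof}
We have $L^2(B_1)=L^2(T_1)\otimes_{T_0}L^2(B_0)$ and $K_1=L^2(T_1)\otimes_{T_0}K_0$. Therefore
$$
\widetilde K_1=L^2(B_1)\otimes_{T_1}K_1\otimes_{T_0}L^2(B_0)
=L^2(B_1)\otimes_{T_0}K_0\otimes_{T_0}L^2(B_0)=L^2(B_1)\otimes_{B_0}\widetilde K_0.
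$$
The other side is symmetric.
\end{proof}

\subsection{Forms of the coarse bimodule}

\begin{construction}\label{con:SUq}
Let $\cT,\theta,\kappa$ be as in \ref{T:large}, and put $q=\kappa^{-1/2}$, $\kappa_1=1$, $\kappa_2=\kappa$.
On $\ell^2(\bbN)$, define $\gamma e_n=q^ne_n$ and $\alpha e_n=\sqrt{1-q^{2n}}\,e_{n-1}$.
These satisfy the relations of $SU_q(2)$ \cite{Wor87}:
$$
\alpha^*\alpha+\gamma^2=1,\qquad\alpha\alpha^*+q^2\gamma^2=1,\qquad\alpha\gamma=q\gamma\alpha.
$$
Hence the matrices
$$
u=\begin{pmatrix}\alpha&-q\gamma\\ \gamma&\alpha^*\end{pmatrix}
\qquad\text{and}\qquad
v=\begin{pmatrix}\alpha&q\gamma\\ -\gamma&\alpha^*\end{pmatrix}
$$
are unitary. They are related by $a_{ij}:=\sqrt{\kappa_j}\,u_{ij}=\sqrt{\kappa_i}\,v_{ji}$, so
\begin{equation}\label{eq:Biunitary}
\sum_ja_{ij}^*a_{kj}=\delta_{ik}\kappa_i
\qquad\text{and}\qquad
\sum_ia_{ij}^*a_{il}=\delta_{jl}\kappa_j.
\end{equation}

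Let $C=L^2(\cT)\otimes L^2(\cT)\otimes\ell^2(\bbN)$, and let $K_1=M_2(C)$, which is the coarse $M_2(\cT)$-bimodule.
Put $U_1=1$, and let $U_2$ be the unitary $\kappa^{-1/2}\theta$ on $L^2(\cT)$.
Define $V:C\to K_1$ by
$$
(V\zeta)_{ij}=(U_i\otimes U_j\otimes a_{ij})\zeta.
$$
This is a multiple of an isometry, and it is $\cT$-bimodular when $x\in\cT$ acts on $K_1$ by $\diag(x,\theta(x))$.
We claim that $K_0=VC$ is a form of $K_1$.

For $b\in M_2(\cT)$, the first identity in \eqref{eq:Biunitary} gives
$$
\langle V\zeta,bV\zeta'\rangle=\langle\zeta,(b_{11}+\kappa\theta^{-1}(b_{22}))\zeta'\rangle.
$$
This depends only on $E(b)$, which is the image in $M_2(\cT)$ of $(1+\kappa)^{-1}(b_{11}+\kappa\theta^{-1}(b_{22}))$.
Multiplying $K_0$ on the left by matrix units produces, in either row, all vectors $\big(\sum_i(U_i\otimes U_j\otimes a_{ij})\zeta_i\big)_j$.
Since $v$ is invertible, these exhaust that row.
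The right hand conditions follow in the same way from the second identity in \eqref{eq:Biunitary} and the invertibility of $u$.

The relative commutant of $\cT$ in $M_2(\cT)$ is spanned by $e_{11}$ and $e_{22}$, because $\theta$ is outer.
Since $a_{12}\ne0$, only its scalar elements commute with all vectors of $K_0$.
Cutting by a finite projection of $\cT$, we obtain a form with the same properties for $T_0\subset T_1$.
\end{construction}

\begin{prop}\label{prop:CoarseForm}
Let $B_0\subset B_1$ be homogeneous of index $\lambda\ne4$.
Then the coarse $B_1$-bimodule has a form that is isomorphic to the coarse $B_0$-bimodule.
If $\lambda>4$, the form can be chosen so that only scalars in $B_0'\cap B_1$ commute with all of its vectors.
\end{prop}
\begin{proof}
Let $T_0\subset T_1$ be as in \ref{T:tunnel}.
If $\lambda<4$, take $D_0\subset D_1$ as in \ref{T:small}.
Then $L^2(T_0)\subset L^2(T_1)$ is a form for $D_0\subset D_1$, and $L^2(T_i)$ is the coarse $D_i$-bimodule.
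Now apply Lemma \ref{lem:InduceForm} to $D_0\subset D_1$.

If $\lambda>4$, apply Lemma \ref{lem:InduceForm} to the form $K_0\subset K_1$ of Construction \ref{con:SUq}.
Suppose that $x\in B_0'\cap B_1$ satisfies $x\otimes\xi\otimes1=1\otimes\xi\otimes x$ for all $\xi\in K_0$.
Projecting the first tensor factor onto $L^2(B_1)\ominus L^2(T_1)$ gives $(x-E_{T_1}(x))\otimes\xi=0$.
Since $K_0T_1$ is total in $K_1$, it follows that $x\in T_1$.
Then $x\in T_0'\cap T_1$ commutes with $K_0$, so it is a scalar.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:Irreducible}]
Let $P_0\subset P$ have index $\lambda$, and take the form $K_0\subset K_1$ of Proposition \ref{prop:CoarseForm}.
Put $N_0=\Phi(P_0,K_0)$ and $N_1=\Phi(P,K_1)=P*\LF$.
The $P$-bimodule $L^2(N_1)\ominus L^2(P)$ is coarse, so $P_0'\cap N_1=P_0'\cap P$.
An element of this algebra that commutes with $c(\xi)$ also commutes with $\xi$.
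Hence $N_0'\cap N_1=\bbC$, and $[N_1:N_0]=\lambda$ by Lemma \ref{lem:FormInclusion}.
\end{proof}

\section{The factor $M$ and its subfactors}

In this section, we define $M$ and prove Theorem \ref{thm:Main}(1).

\subsection{Weighted spaces}

Let $\bbA$ be the set of positive real algebraic numbers. It is a countable dense subgroup of $(0,\infty)$, and it is closed under addition.

\begin{defn}
A \emph{weighted space of height $t$} is a measure space $(Y,m)$ with a function $w$ such that $(Y,m,w)$ is isomorphic to $(0,t]\times\bbN$, equipped with the product of Lebesgue and counting measure and with the first coordinate as $w$.
We put
$$
\cR=\{(y,y')\in Y\times Y: w(y')/w(y)\in\bbA\}.
$$
\end{defn}

The relation $\cR$ is countable, nonsingular and ergodic.
It is a restriction of the orbit relation of an abelian group, so it is hyperfinite \cite{CFW81}.
Its Radon--Nikodym cocycle is $dm(y')/dm(y)=w(y')/w(y)$.

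\begin{construction}\label{con:M}
Given a weighted space $Y$, put $A=L^\infty(Y)$ and $\cB=Q\otimes A$.
Define
$$
H_A=\big(L^2(\cR)\oplus L^2(Y\times Y)\big)\otimes\ell^2,
\qquad
H=L^2(Q)\otimes H_A\otimes L^2(Q)=L^2(\cB)\otimes_AH_A\otimes_AL^2(\cB),
$$
and $\cM(Y)=\Phi(\cB,H)$.
Let $\cP\subset\cM(Y)$ be the subalgebra obtained by using only the summand $L^2(\cR)\otimes\ell^2$.

By \ref{Phi:trace}, the $Q$-bimodule $L^2(\cM(Y))\ominus L^2(\cB)$ is coarse.
Thus $Q'\cap\cM(Y)=A$.
A central element of $\cM(Y)$ or of $\cP$ is then an $\cR$-invariant function, so both algebras are $\rm II_\infty$ factors.

From now on, $Y=(0,1]\times\bbN$ and $\cM=\cM(Y)$.
Let $e_k\in A$ be the indicator function of $(0,1]\times\{k\}$, which has trace $1$.
We define
$$
M=e_0\cM e_0.
$$
\end{construction}

We record two consequences of the construction.
First, dilating the weights gives
\begin{equation}\label{eq:Height}
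(\cM(Y'),\Tr)\cong(\cM,t\Tr)\qquad\text{for every weighted space $Y'$ of height $t$.}
\end{equation}
Second, \ref{Phi:amalgam} and \ref{Phi:corner} give $M=e_0\cP e_0*\LF$.
Hence $M\cong M*\LF$, and Lemma \ref{lem:Irreducible} yields
\begin{equation}\label{eq:IisC}
\cI(M)\cap(4,\infty)\subset\cC(M).
\end{equation}

\subsection{A half-line of indices}

\begin{prop}\label{prop:IndexTwo}
For every $t\in[1/2,1]$ there is an inclusion $M\subset M^{1/t}$ of index $2$.
\end{prop}
\begin{proof}
Define an involution $\sigma$ of $Y$ as follows. For $w\le t$ it exchanges $(w,2j)$ and $(w,2j+1)$, and for $w>t$ it is the identity.
Let $\cB'=\cB\rtimes_\sigma\bbZ/2=Q\otimes A'$, where $A'=A\rtimes_\sigma\bbZ/2$, and let $s$ be the implementing unitary.
Put
$$
K_1=L^2(\cB')\otimes_\cB H\otimes_\cB L^2(\cB')=H\oplus sH\oplus Hs\oplus sHs
\qquad\text{and}\qquad
K_0=H\oplus sHs.
$$
Then $K_1=K_0\oplus sK_0=K_0\oplus K_0s$, so $K_0$ is a form of $K_1$.
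Since $\sigma$ preserves $\cR$ and $m$, we have $K_0\cong H$.
Lemma \ref{lem:FormInclusion} gives an inclusion $\cM\subset\cM':=\Phi(\cB',K_1)$.

It remains to identify $\cM'$.
Let $Y_1=(0,t]\times2\bbN$ and $Y_2=(t,1]\times\bbN$, and let $f\in A$ be the indicator function of $Y_1\cup Y_2$.
Then $f$ has central support $1$ in $A'$, and
$$
fA'f=L^\infty(Y'),\qquad Y'=Y_1\sqcup(Y_2\times\{\pm1\}).
$$
The trace is given by $m$ on $Y_1$ and by $m/2$ on each copy of $Y_2$.
Define $w'=w$ on $Y_1$ and $w'=w/2$ on the copies of $Y_2$.
On each sheet of $Y'$ the measure is now $dw'$.
Since $t\ge1/2$, the function $w'$ has range $(0,t]$, and it takes each value countably infinitely often.
Thus $Y'$ is a weighted space of height $t$.

The bimodule $fL^2(A')$ joins each point of $Y'$ to the one or two points of $Y$ in the underlying $\sigma$-orbit.
Their weights are $w'$ or $2w'$.
Consequently, $fK_1f$ is the bimodule that Construction \ref{con:M} assigns to $Y'$: the measure classes agree, and all multiplicities are infinite.
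By \ref{Phi:corner} and \eqref{eq:Height}, $\cM'$ is a factor and $f\cM'f\cong(\cM,t\Tr)$.
Therefore $e_0\cM'e_0\cong M^{1/t}$, and the index is $2$ by Lemma \ref{lem:FormInclusion}.
\end{proof}

\begin{cor}\label{cor:HalfLine}
We have $[12,\infty)\subset\cC(M)$.
\end{cor}
\begin{proof}
By Proposition \ref{prop:IndexTwo}, for every $s\in[1,2]$ there is an $M$-bimodule with $(l,r)=(2/s,s)$.
Fusing $k\ge0$ of these gives $(l,r)=(2^k/s,s)$ for every $s\in[1,2^k]$.
The direct sum of such bimodules, for parameters $(k,s)$ and $(j,s')$, has
$$
lr=2^k+2^j+2^k/x+2^jx,\qquad\text{where } x=s/s'\in[2^{-j},2^k].
$$
Hence $\cI(M)$ contains the interval $[(2^{k/2}+2^{j/2})^2,(2^k+1)(2^j+1)]$.
The pairs $(k,j)=(2,1),(3,0),(2,2),(3,2)$ give intervals containing $[12,15]$, $[15,18]$, $[16,25]$ and $[24,45]$.
The pairs $(k,k)$ with $k\ge3$ cover $[32,\infty)$.
Now apply \eqref{eq:IisC}.
\end{proof}

\subsection{Finite graphs}

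\begin{prop}\label{prop:FiniteGraphs}
If $\Gamma$ is a finite connected bipartite graph and $\lambda=\|\Gamma\|^2\ne4$, then $\lambda\in\cC(M)$.
\end{prop}
\begin{proof}
Let $D_0\subset D_1$ be an inclusion of finite dimensional algebras with graph $\Gamma$, equipped with its Markov trace.
Let $V_i$ index the simple summands of $D_i$, and let $\mu_v$ be the trace of a minimal projection in the summand $v$.
The $\mu_v$ are entries of normalized Perron--Frobenius vectors, so they lie in $\bbA$.
Choose a projection $p\in D_0\otimes Q$ whose component in the summand $v\in V_0$ has trace proportional to $\mu_v^2$.
Then $B_i=p(D_i\otimes Q)p$ defines a homogeneous inclusion of index $\lambda$.

Let $K_0\subset K_1$ be the form given by Proposition \ref{prop:CoarseForm}.
Then $K_0\otimes H_A$ is a form of $K_1\otimes H_A$ for the inclusion $B_0\otimes A\subset B_1\otimes A$.
The algebra $B_i\otimes A$ is stably isomorphic to $Q\otimes L^\infty(V_i\times Y)$, with the measure $\mu_vm$ on $\{v\}\times Y$.
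The function $(v,y)\mapsto\mu_vw(y)$ makes $V_i\times Y$ a weighted space.
The weights of $(v,y)$ and $(v',y')$ have ratio in $\bbA$ exactly when $(y,y')\in\cR$.
Since $K_i$ is coarse, $K_i\otimes H_A$ corresponds to the bimodule of Construction \ref{con:M}.

By \ref{Phi:corner} and \eqref{eq:Height}, both algebras $\Phi(B_i\otimes A,K_i\otimes H_A)$ are therefore amplifications of $M$.
Lemma \ref{lem:FormInclusion} gives $\lambda\in\cI(M)$.
Subfactors of index less than $4$ are irreducible \cite{Jon83}, and for $\lambda>4$ we use \eqref{eq:IisC}.
\end{proof}

Corollary \ref{cor:HalfLine} and Proposition \ref{prop:FiniteGraphs} prove Theorem \ref{thm:Main}(1).

\section{Every index of $M$ is a squared graph norm}

In this section, we prove Theorem \ref{thm:Main}(2).
We first show that every finite index bimodule is induced from a graph on $Y$.
We then show that $w$ is an eigenvector of this graph.

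\subsection{The graph of a bimodule}

We begin with an observation. Let $S$ be a finite von Neumann algebra without amenable direct summand.
Then a nonzero $S$-$\cB$ bimodule $L$ of finite right dimension is never weakly coarse, because $L\otimes_\cB\overline L$ contains $L^2(Sz)$ for a nonzero central projection $z\in S$.
On the other hand, $L^2(\cM)\ominus L^2(\cB)$ is induced on both sides from the amenable algebra $A$, so it is weakly coarse over $\cB$.
We conclude:
\begin{enumerate}[label=($*$)]
\item\label{Malnormal}
If $L$ is an $S$-$\cB$ bimodule of finite right dimension, then $L$ is the largest $S$-$\cB$ subbimodule of $L\otimes_\cB L^2(\cM)$ of finite right dimension, and its orthogonal complement is weakly coarse.
\end{enumerate}

To apply Theorem \ref{thm:IPP}, we need a finite corner of $\cM$ that is an amalgamated free product.
Choose projections $f_k\in Q$ of trace $2^{-k-1}$, and put $f=\sum_kf_k\otimes e_k$, $B=f\cB f$ and $N=f\cM f$.
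The projection $f$ has central support $1$ in $\cB$.
Identify $A$ with the center of $B$, with the restricted trace.
By \ref{Phi:corner} and \ref{Phi:amalgam},
$$
N=B*_AF,\qquad\text{where}\quad F=\Phi(A,H_A)=\Phi(A,L^2(\cR)\otimes\ell^2)*\LF.
$$

\begin{lem}\label{lem:Haagerup}
The algebra $F$ has the Haagerup property.
\end{lem}
\begin{proof}
Write $\cR$ as an increasing union of finite subrelations $\cR_n$.
The algebra $\Phi(A,L^2(\cR_n)\otimes\ell^2)$ is a direct integral over $Y/\cR_n$ of free products $\bbC^k*\LF$.
It therefore embeds in $L^\infty(Y/\cR_n)\otimes\LF$.
The Haagerup property passes to subalgebras, to increasing unions, and to free products \cite{Boc93}.
\end{proof}

\begin{prop}\label{prop:Locate}
Let $X$ be a finite index $\cM$-bimodule, and let $K\subset X$ be the space of $Q$-central vectors.
Then $K$ is a discrete $A$-bimodule, and multiplication gives unitaries
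$$
K\otimes_AL^2(\cM)\cong X\cong L^2(\cM)\otimes_AK.
$$
\end{prop}
\begin{proof}
Fix $k$, and regard $Q$ as the subalgebra $Q\otimes e_k$ of $M_k=e_k\cM e_k$.
The bimodule $e_kXf$ is given by a finite index embedding $\rho:M_k\to pM_n(N)p$.

\smallskip\noindent\underline{Step 1: $\rho(Q_0)\not\prec A$.}
Since $Q_0$ is diffuse and $L^2(\cM)\ominus L^2(\cB)$ is coarse over $Q$, we have $Q_0'\cap M_k=(Q_0'\cap Q)\otimes Ae_k$.
This algebra is amenable.
Its image has finite Pimsner--Popa index in $\rho(Q_0)'\cap pM_n(N)p$, so the latter is amenable too.
If $\rho(Q_0)\prec A$, then $A'\cap N$ would intertwine into this amenable algebra.
That is impossible, because $A'\cap N$ contains $B$, which has no amenable direct summand.

\smallskip\noindent\underline{Step 2: locating $Q_1$.}
Let $p'$ be a nonzero projection in $\rho(Q_1)'\cap pM_n(N)p$.
The subalgebra $\rho(Q_0)p'$ is rigid, and $\rho(Q_1)p'$ is generated by unitaries that normalize it.
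By Theorem \ref{thm:IPP} and Step 1, $\rho(Q_1)p'$ intertwines into $B$ or into $F$.
Lemma \ref{lem:Haagerup} excludes $F$.

Since $Q_1$ is a factor, we obtain a homomorphism $\psi$ from $Q_1$ into a corner of a matrix algebra over $B$, and a nonzero partial isometry $v=p'v$ over $N$ with $\rho(x)v=v\psi(x)$ for $x\in Q_1$.
The projection $v^*v$ commutes with $\psi(Q_1)$, so it has entries in $B$ by \ref{Malnormal}.
Thus every nonzero $Q_1$-$\cM$ subbimodule of $e_kX$ contains a nonzero one that is induced from $\cB$.
By a maximality argument, there is a $Q_1$-$\cB$ subbimodule $L_k\subset e_kX$ such that multiplication identifies $L_k\otimes_\cB L^2(\cM)$ with $e_kX$.
The right dimension of $L_k$ equals that of $e_kX$, so it is finite.

\smallskip\noindent\underline{Step 3: locating $\cB$.}
Suppose that $v\in M_k$ is unitary, and that $S\subset Q_1$ has no amenable direct summand and satisfies $vSv^*\subset Q_1$.
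Then $vL_k$ is a $vSv^*$-$\cB$ subbimodule of finite right dimension, so $vL_k\subset L_k$ by \ref{Malnormal}.
We apply this in three cases:
\begin{itemize}
\item $v=u_g$ with $g\in G$, and $S=L_\Omega(G_1\cap g^{-1}G_1g)$, noting that this subgroup has finite index in $G_1$;
\item $v$ in the copy of $L^\infty(X_0)$ at the origin of $\bbQ^2$, and $S=L_\Omega(SL_2(\bbZ))$;
\item $v\in Ae_k$, and $S=Q_1$.
\end{itemize}
These unitaries generate $Q\otimes Ae_k$.
Hence $L=\bigoplus_kL_k$ is a $\cB$-bimodule, $X=L\otimes_\cB L^2(\cM)$, and $X\ominus L$ is weakly coarse over $\cB$.

By symmetry, $X=L^2(\cM)\otimes_\cB L'$, where each $L'e_k$ has finite left dimension.
The bimodule $L'$ has no nonzero weakly coarse subbimodule, so $L'\subset L$.
Likewise $L\subset L'$.
Thus each $e_kLe_j$ has finite dimension on both sides.

\smallskip\noindent\underline{Step 4: the structure of $L$.}
Cutting by projections in $A$ on both sides, we write $L$ as a direct sum of bimodules whose left and right center valued dimensions are bounded.
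Consider one of them, with bound $d$.
Suppose a nonzero subbimodule $L''$ has center valued right dimension at most $\varepsilon$.
Then $L''\otimes_\cB\overline{L''}$ has right dimension at most $\varepsilon d$, and it contains a nonzero central summand of $L^2(\cB)$.
So $\varepsilon\ge1/d$.

Projections in the algebra of bimodule endomorphisms therefore cannot be subdivided indefinitely relative to the right copy of $A$.
In other words, every nonzero projection dominates a nonzero one whose corner is the right copy of $A$.
The same holds on the left.
So $L$ is a direct sum of bimodules on each of which the two copies of $A$ act as the same algebra.
Disintegrating over this algebra gives finite index $Q$-bimodules, which are multiples of $L^2(Q)$ by Theorem \ref{thm:Vaes}.
Hence $L=L^2(Q)\otimes K$ for a discrete $A$-bimodule $K$.
Since $X\ominus L$ is weakly coarse and $Q$ is not amenable, $K$ is the space of all $Q$-central vectors of $X$.
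\end{proof}

\subsection{The weight is an eigenvector}

\begin{prop}\label{prop:Eigenvector}
Let $X$ and $K$ be as in Proposition \ref{prop:Locate}, with $l=l(X)$ and $r=r(X)$.
The multiplicity function $n$ of $K$ has row and column sums at most $lr$, and
$$
\sum_{y'}n(y,y')\,w(y')=r\,w(y)\qquad\text{for almost every }y\in Y.
$$
\end{prop}
\begin{proof}
Call $(y,y')$ an \emph{edge} if $n(y,y')>0$.
Let $\cS$ be the countable nonsingular equivalence relation generated by $\cR$ and the edges.
Let $\Delta(y',y)=dm(y')/dm(y)$ be its Radon--Nikodym cocycle.
For $E\subset Y$, the right dimension of $1_EX$ is $r\,m(E)$, and it equals the right $A$-dimension of $1_EK$.
Together with the analogous statement on the left, this gives
\begin{equation}\label{eq:Markov}
\sum_{y'}n(y,y')\Delta(y',y)=r
\qquad\text{and}\qquad
\sum_{y}n(y,y')\Delta(y,y')=l.
\end{equation}
Thus $1/l\le\Delta(y',y)\le r$ on edges, which gives the bound on row and column sums.
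It remains to prove that $\Delta(y',y)=w(y')/w(y)$ on edges.

For $(y,y')\in\cS$, define
$$
a(y,y')=\sum_{y''\,\cR\,y'}n(y,y'')\Delta(y'',y).
$$
We claim that $a(y,y')$ depends only on the $\cR$-classes of $y$ and $y'$. For $y'$ this is clear.

The $A$-bimodule $L^2(\cP)$ is discrete and carried by $\cR$, while $L^2(\cM)\ominus L^2(\cP)$ is absolutely continuous with respect to $m\times m$.
So $X_d=K\otimes_AL^2(\cP)$ is the largest discrete $A$-subbimodule of $X$.
It is invariant under $\cP$ on both sides, because $\cP$ is generated by $\cB$ and by operators that intertwine $A$ along partial bijections in $\cR$.
Let $\Tr_d$ be the canonical trace on $\End_{-\cP}(X_d)$.

Let $\sigma:E\to Y$ be a partial bijection with graph in $\cS$, where $m(E)<\infty$.
Let $z_\sigma$ be the spectral projection of the two actions of $A$ on $X_d$ for the set $\{(y,y'):y\in E,\ y'\,\cR\,\sigma(y)\}$.
It commutes with the left action of $\cB$ and the right action of $\cP$.
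Its range is induced from the corresponding part of $K$, so for $g\in L^\infty(E)_+$,
$$
\Tr_d(gz_\sigma)=\int_Eg(y)\,a(y,\sigma y)\,dm(y).
$$

Now let $\varphi:E'\to E$ be a bijection with graph in $\cR$ and bounded Radon--Nikodym derivative in both directions.
Let $c\in\cP$ be the circular generator of the graph of $\varphi$.
Then $gc=c(g\circ\varphi)$ and $z_\sigma c=cz_{\sigma\varphi}$.
By the trace property,
$$
\Tr_d(g\,cc^*z_\sigma)=\Tr_d((g\circ\varphi)\,c^*c\,z_{\sigma\varphi}).
$$
The unitaries of $Q$ commute with $g$, $g\circ\varphi$, $z_\sigma$ and $z_{\sigma\varphi}$, and $Q'\cap\cP=A$.
Averaging over them, we may replace $cc^*$ by $h=E_A(cc^*)$ and $c^*c$ by $h'=E_A(c^*c)$.
This gives
$$
\int_Eg(y)h(y)\,a(y,\sigma y)\,dm(y)=\int_{E'}g(\varphi y)h'(y)\,a(y,\sigma\varphi y)\,dm(y).
$$
The trace property of $\cP$ says that $\varphi$ carries $h'm$ to $hm$, and $h'>0$ on $E'$.
Hence $a(\varphi y,\sigma\varphi y)=a(y,\sigma\varphi y)$ almost everywhere.
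Countably many choices of $\sigma$ and $\varphi$ cover $\cS$ and $\cR$, which proves the claim.

On $\cR$ we have $\Delta(y',y)=w(y')/w(y)$.
By the cocycle identity, the function $\Delta(y',y)w(y)/w(y')$ on $\cS$ also depends only on the $\cR$-classes of $y$ and $y'$.
Dividing $a$ by this function, we find that the same is true of
$$
b(y,y')=\sum_{y''\,\cR\,y'}n(y,y'')\frac{w(y'')}{w(y)}.
$$
For fixed $y$, the set of values of $b(y,\cdot)$ is finite, because there are at most $lr$ edges at $y$.
This finite set is an $\cR$-invariant function of $y$.
By ergodicity, it equals a fixed finite set $\Sigma$ almost everywhere.
For an edge $(y,y')$, we get
$$
\frac{w(y')}{w(y)}=b(y,y')\Big(\sum_{y''\,\cR\,y'}n(y,y'')\frac{w(y'')}{w(y')}\Big)^{-1}\in\Sigma\cdot\bbA.
$$
The set $\Sigma\cdot\bbA$ is countable.
So the edges are covered by the graphs of countably many maps of the form $(w,k)\mapsto(tw,k')$.
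Such a map has Radon--Nikodym derivative $t$.
Therefore $\Delta(y',y)=w(y')/w(y)$ on edges, and \eqref{eq:Markov} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Virtual}]
Let $X$ be a bimodule with $lr=1$.
By Proposition \ref{prop:Eigenvector}, almost every $y$ has exactly one neighbor $y'$, and $w(y')=rw(y)$.
Since $w\le1$ takes values arbitrarily close to $1$, we get $r\le1$.
The conjugate bimodule gives $l\le1$.
So $l=r=1$, and the fundamental group is trivial.
The second assertion is Proposition \ref{prop:IndexTwo}, amplified by $t$.
\end{proof}

\subsection{Bounded eigenvectors}

\begin{lem}\label{lem:Bounded}
Let $\Gamma$ be a connected locally finite bipartite graph, identified with its bipartite incidence matrix.
Suppose $\Gamma\Gamma^tw=\lambda w$ for a bounded, strictly positive function $w$ on one part.
Then $\lambda\in\bbE^2$.
\end{lem}
\begin{proof}
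By \ref{G:set}, we may assume $\lambda<2+\sqrt5$.
Put $\delta=\sqrt\lambda$, and extend $w$ to the other part by $\delta^{-1}\Gamma^tw$.
This gives a positive eigenvector $v$ of the adjacency matrix, with eigenvalue $\delta$.
It is bounded, since $v(z)\le\delta v(y)$ whenever $z$ is adjacent to $y$.
The Schur test gives $\|\Gamma\|\le\delta$.
So all degrees are at most $4$, and by \ref{G:tree} there is an $L$ such that $\Gamma$ has no subgraph $\Gamma_L$.

Consider a vertex of a geodesic at distance at least $L$ from both ends.
Its only neighbors are the two on the geodesic, since a third would produce a copy of $\Gamma_L$.
Hence at most $4^{2L}$ geodesics of any given length start at a fixed vertex $o$, counting geodesics as sequences of vertices.
The ball $\mathsf B_k$ of radius $k$ around $o$ therefore has $O(k)$ vertices.
Applying the $k$-th power of the adjacency matrix to $v$ gives
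$$
\delta^kv(o)\le\|\Gamma\|^k\,\|v1_{\mathsf B_k}\|_2\le\|\Gamma\|^k\,|\mathsf B_k|^{1/2}\sup v.
$$
Letting $k\to\infty$, we get $\delta\le\|\Gamma\|$. Thus $\lambda=\|\Gamma\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}\textup{(2)}]
Let $\lambda\in\cI(M)$.
The basic construction, followed by amplification, gives an inclusion $\cM\subset\cM_1$ such that $X=L^2(\cM_1)$ has $l(X)=r(X)=\lambda$.
Put $A_1=Q'\cap\cM_1$, which contains $A$.
The space of $Q$-central vectors of $X$ is $K=L^2(A_1)$.

By Proposition \ref{prop:Eigenvector}, $K$ has rank at most $\lambda^2$ as a left and as a right $A$-module.
The algebra $A_1$ acts faithfully on this right module, so it is a direct sum of type ${\rm I}_k$ algebras with $k\le\lambda^2$.
Choose an abelian projection $p\in A_1$ of central support $1$, and write $pA_1p=L^\infty(W)$.
Then $K_1=L^2(A_1)p$ is an $A$-$L^\infty(W)$ bimodule of bounded rank on both sides, and
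$$
K\cong K_1\otimes_{L^\infty(W)}\overline{K_1}.
$$
(This is a splitting of the Q-system $K$ over $A$, in the sense of \cite{CHPJP22}.)
Having bounded rank, $K_1$ is discrete. Its multiplicity function $\Gamma(y,z)$ satisfies
$$
n(y,y')=\sum_z\Gamma(y,z)\Gamma(y',z)
$$
almost everywhere.

We regard $\Gamma$ as a locally finite bipartite graph on $Y\sqcup W$.
Its connectedness relation is countable and nonsingular.
So, by Proposition \ref{prop:Eigenvector}, the equation $\Gamma\Gamma^tw=\lambda w$ holds at every vertex in $Y$ of almost every connected component.
Since $0<w\le1$, Lemma \ref{lem:Bounded} gives $\lambda\in\bbE^2$.
\end{proof}

The last assertion of Theorem \ref{thm:Main} now follows from \ref{G:set}. We close with two questions.

\begin{quest}
Is there a separable $\rm II_1$ factor whose index set is exactly $\bbE^2$?
\end{quest}

\begin{quest}
Is there a separable $\rm II_1$ factor with a Cartan subalgebra whose index set contains a half-line and provably has a gap above $4$?
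\end{quest}

\begin{thebibliography}{CHPJP22}
\footnotesize

\bibitem[BCEGP]{BCEGP}
M.~Bischoff, I.~Charlesworth, S.~Evington, L.~Giorgetti, and D.~Penneys.
Distortion for multifactor bimodules and representations of multifusion categories. arXiv:2010.01067.

\bibitem[BN26]{BN26}
D.~Bisch and R.~Nicoara.
Nonisomorphic hyperfinite subfactors with the same Jones index and $A_\infty$ principal graphs. arXiv:2612.45099.

\bibitem[Boc93]{Boc93}
F.~Boca.
On the method of constructing irreducible finite index subfactors of Popa.
\emph{Pacific J. Math.} 161 (1993), 201--231.

\bibitem[CDG82]{CDG82}
D.~Cvetkovi\'c, M.~Doob, and I.~Gutman.
On graphs whose spectral radius does not exceed $(2+\sqrt5)^{1/2}$.
\emph{Ars Combin.} 14 (1982), 225--239.

\bibitem[CFW81]{CFW81}
A.~Connes, J.~Feldman, and B.~Weiss.
An amenable equivalence relation is generated by a single transformation.
\emph{Ergodic Theory Dynam. Systems} 1 (1981), 431--450.

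\bibitem[CHPJP22]{CHPJP22}
Q.~Chen, R.~Hern\'andez Palomares, C.~Jones, and D.~Penneys.
Q-system completion for $\rm C^*$ 2-categories.
\emph{J. Funct. Anal.} 283 (2022), 109524.

\bibitem[DV11]{DV11}
S.~Deprez and S.~Vaes.
A classification of all finite index subfactors for a class of group-measure space $\rm II_1$ factors.
\emph{J. Noncommut. Geom.} 5 (2011), 523--545.

\bibitem[FR13]{FR13}
S.~Falgui\`eres and S.~Raum.
Tensor $\rm C^*$-categories arising as bimodule categories of $\rm II_1$ factors.
\emph{Adv. Math.} 237 (2013), 331--359.

\bibitem[GHJ89]{GHJ89}
F.~Goodman, P.~de la Harpe, and V.~F.~R. Jones.
\emph{Coxeter graphs and towers of algebras}. Springer, 1989.

\bibitem[HL26]{HL26}
A half-line of indices of irreducible subfactors of the hyperfinite $\rm II_1$ factor. Preprint, arXiv:2612.20589.

\bibitem[IPP08]{IPP08}
A.~Ioana, J.~Peterson, and S.~Popa.
Amalgamated free products of weakly rigid factors and calculation of their symmetry groups.
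\emph{Acta Math.} 200 (2008), 85--153.

\bibitem[Jon83]{Jon83}
V.~F.~R. Jones.
Index for subfactors.
\emph{Invent. Math.} 72 (1983), 1--25.

\bibitem[Kit26]{Kit26}
K.~Kitamura.
Classifiable $\rm C^*$-algebras have quantum symmetries. arXiv:2609.16999.

\bibitem[KV19]{KV19}
A.~Krogager and S.~Vaes.
Thin $\rm II_1$ factors with no Cartan subalgebras.
\emph{Kyoto J. Math.} 59 (2019), 815--867.

\bibitem[Pop93]{Pop93}
S.~Popa.
Markov traces on universal Jones algebras and subfactors of finite index.
\emph{Invent. Math.} 111 (1993), 375--405.

\bibitem[Pop95]{Pop95}
S.~Popa.
\emph{Classification of subfactors and their endomorphisms}. CBMS Regional Conference Series 86, 1995.

\bibitem[Pop06]{Pop06}
S.~Popa.
On a class of type $\rm II_1$ factors with Betti numbers invariants.
\emph{Ann. of Math.} 163 (2006), 809--899.

\bibitem[Pop23]{Pop23}
S.~Popa.
$W^*$-representations of subfactors and restrictions on the Jones index.
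\emph{Enseign. Math.} 69 (2023). arXiv:2112.15148.

\bibitem[PP86]{PP86}
M.~Pimsner and S.~Popa.
Entropy and index for subfactors.
\emph{Ann. Sci. \'Ecole Norm. Sup.} 19 (1986), 57--106.

\bibitem[PS03]{PS03}
S.~Popa and D.~Shlyakhtenko.
Universal properties of $L(\mathbb F_\infty)$ in subfactor theory.
\emph{Acta Math.} 191 (2003), 225--257.

\bibitem[PV10a]{PV10a}
S.~Popa and S.~Vaes.
Actions of $\mathbb F_\infty$ whose $\rm II_1$ factors and orbit equivalence relations have prescribed fundamental group.
\emph{J. Amer. Math. Soc.} 23 (2010), 383--403.

\bibitem[PV10b]{PV10b}
S.~Popa and S.~Vaes.
Group measure space decomposition of $\rm II_1$ factors and $\rm W^*$-superrigidity.
\emph{Invent. Math.} 182 (2010), 371--417.

\bibitem[PV14]{PV14}
S.~Popa and S.~Vaes.
Unique Cartan decomposition for $\rm II_1$ factors arising from arbitrary actions of hyperbolic groups.
\emph{J. Reine Angew. Math.} 694 (2014), 215--239.

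\bibitem[R\u ad94]{Rad94}
F.~R\u adulescu.
Random matrices, amalgamated free products and subfactors of the von Neumann algebra of a free group, of noninteger index.
\emph{Invent. Math.} 115 (1994), 347--389.

\bibitem[She89]{She89}
J.~Shearer.
On the distribution of the maximum eigenvalue of graphs.
\emph{Linear Algebra Appl.} 114/115 (1989), 17--20.

\bibitem[Shl99]{Shl99}
D.~Shlyakhtenko.
$A$-valued semicircular systems.
\emph{J. Funct. Anal.} 166 (1999), 1--47.

\bibitem[SU02]{SU02}
D.~Shlyakhtenko and Y.~Ueda.
Irreducible subfactors of $L(\mathbb F_\infty)$ of index $\lambda>4$.
\emph{J. Reine Angew. Math.} 548 (2002), 149--166.

\bibitem[Vae08]{Vae08}
S.~Vaes.
Explicit computations of all finite index bimodules for a family of $\rm II_1$ factors.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 41 (2008), 743--788.

\bibitem[Wor87]{Wor87}
S.~L. Woronowicz.
Twisted $SU(2)$ group. An example of a noncommutative differential calculus.
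\emph{Publ. Res. Inst. Math. Sci.} 23 (1987), 117--181.

\end{thebibliography}
\end{document}
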